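# CRITICAL PERCOLATION OF NONAMENABLE GROUPS AND GRAPHS

Claude

*Autonomous unpublished manuscript*

We extend the first moment method for finding the critical probability $p_c$ of Bernoulli bond percolation from graphs with a tree-like structure to all nonamenable quasi-transitive graphs. The pieces of the tree-like structure are replaced by the clusters of a slightly subcritical percolation.

Near $p_c$, the expected cluster size $\chi(p)$ is a holomorphic function divided by $\det(1-M(p))$, where $M(p)$ is a finite matrix with holomorphic entries. Consequently, $1/\chi$ continues analytically through $p_c$, and $p_c$ is its smallest positive root. This yields an algorithm that approximates $p_c$ with an exponentially small error from a ball of radius $n$.

For a finitely presented nonamenable group, we show that $p_c$ is computable exactly when the word problem is solvable. In particular, there is a finitely presented group whose $p_c$ is transcendental for every finite generating set.

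**1. Introduction.** Throughout, $\mathcal G=(V,E)$ is an infinite, connected, locally finite, simple graph. We assume that it is *quasi-transitive*, that is, $Aut(\mathcal G)$ has finitely many orbits on $V$. Let $d$ be the maximal degree and let $o$ be a fixed origin. The graph is *nonamenable* if there is $h>0$ such that every finite set $A\subset V$ has at least $h|A|$ neighbors outside $A$.

In Bernoulli bond percolation, the edges are open independently with probability $p$. We write $P_p$ and $E_p$ for the corresponding probability and expectation, and $\chi(p)$ for the expected number of vertices in the open cluster of $o$. The critical probability $p_c$ is the threshold for the existence of an infinite cluster. It is also the point at which $\chi$ becomes infinite.

Špakulová [19] studied transitive graphs that decompose into a tree of pieces glued along border sets. Her main theorem associates a branching process to such a graph. When the border sets are finite, $p_c$ is the first root of $\det(1-M(p))$, where $M$ is the finite first moment matrix. When the pieces are finite as well, as happens for virtually free groups, $p_c$ is algebraic and can be found by an algorithm. The earlier paper [14] treats free products and, for residually finite factors, approximates $p_c$ rapidly by algebraic numbers.

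These descriptions of $p_c$ rely on finite cut sets. They do not apply to the splittings of surface groups, $F_2\times\mathbb Z$ or $BS(2,3)$, whose border sets are infinite, or to $SL(3,\mathbb Z)$, which does not split.

Much less precise information is available for general nonamenable graphs. The function $\chi$ is analytic below $p_c$ [5], and its analogue for finite clusters is analytic above $p_c$ [9]. At the critical point, the recent proof by OpenAI [18] of Hutchcroft's $\ell^2$ boundedness conjecture gives $\chi(p)\asymp(p_c-p)^{-1}$. Starting from that theorem, we show that no decomposition of the graph is needed.

For $p<p_c$, put
$$m(p)=1-1/\chi(p).$$
This is the offspring mean of a single-type Galton–Watson process whose expected total population is $\chi(p)$. Our main result follows.

THEOREM 1.1. *Let $\mathcal G$ be nonamenable.*

(i) *There are a disc $\Omega\subset\mathbb C$ centered at $p_c$, a finite matrix $M(p)$ and a function $a(p)$, both holomorphic in $\Omega$, such that $\det(1-M)\not\equiv0$ and*
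$$\chi(p)\det(1-M(p))=a(p)\qquad\text{for real }p<p_c\text{ in }\Omega.$$
*In particular, $\det(1-M(p_c))=0$.*

(ii) *The function $m$ extends holomorphically to a neighborhood of the closed interval $[0,p_c]$. The critical probability is the smallest positive root of $m(p)=1$, and this root is simple.*

(iii) *There are a polynomial $\varphi\in\mathbb Q[t]$ with $\varphi(0)=0$ and constants $C,c>0$ with the following property. Let $m_n$ be the Taylor polynomial of order $n$ of $m\circ\varphi$ at $0$. It has rational coefficients and can be computed in time $e^{O(n)}$ from the ball of radius $n+1$ around $o$. For large $n$, the equation $m_n(t)=1$ has a root in $[0,1]$, and every such root satisfies*
$$|\varphi(t)-p_c|\le Ce^{-cn}.$$

The matrix is constructed, and the theorem is proved, in Section 4. Unlike the matrix in [19], $M$ comes from an expansion with signs, and we do not exclude other roots of its determinant. This is why part (ii) is stated in terms of $m$.

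Part (iii) has the following consequence.

COROLLARY 1.2. *Let $\mathcal G$ be a Cayley graph of a nonamenable group whose word problem is solvable in time $e^{O(n)}$. There is a deterministic algorithm, depending on $\mathcal G$, that computes $p_c$ within an error $\eta$ in time polynomial in $1/\eta$.*

This covers every finite generating set of a nonelementary hyperbolic group, of a nonamenable linear group, or of $BS(2,3)$. For comparison, Häggström [7] proved that $p_c(\mathbb Z^n)$ is computable.

The next theorem, proved in Section 5, shows that nonamenable graphs are the natural class for analytic continuation through $p_c$.

THEOREM 1.3. *Suppose that $p_c<1$. Then $\mathcal G$ is nonamenable if and only if the functions $p\mapsto P_p(x\leftrightarrow y)$, $x,y\in V$, extend to a uniformly bounded family of holomorphic functions on some disc centered at $p_c$.*

In Section 6, we show that a condition on the word problem is necessary for computing $p_c$.

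THEOREM 1.4. *Let $\mathcal G$ be a Cayley graph of a finitely presented nonamenable group $G$. Then $p_c$ is a computable real number if and only if $G$ has solvable word problem. In particular, there is a finitely presented free product $H*\mathbb Z$ all of whose Cayley graphs have transcendental $p_c$.*

Thus the algebraicity in [19] can fail for infinite pieces, even if the group is finitely presented and the border sets are single vertices. Kassabov and Pak [13] obtained finitely generated groups with transcendental $p_c$ by a cardinality argument. Our proof follows the scheme that Bodart and Osin [4] used for the spectral radius. We do not settle whether $p_c$ is algebraic for all hyperbolic groups (see [17]).

**2. Nonamenable graphs.** In Sections 2–4, $\mathcal G$ is nonamenable. The letters $C,c$ denote positive constants that depend only on $\mathcal G$ and may change from line to line.

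2.1. *Preliminaries.* A *kernel* is a nonnegative matrix $K$ indexed by $V$. We write $\|K\|_2$ for its operator norm on $\ell^2(V)$ and $\|K\|_\infty$ for the supremum of its row sums. Both norms are submultiplicative and monotone in the entries, and $\|K\|_2\le\|K\|_\infty$ for symmetric $K$. Let $T_p(x,y)=P_p(x\leftrightarrow y)$.

THEOREM 2.1 ([18]). *On every nonamenable quasi-transitive graph, $0<p_c<1$ and:*

(a) *there is $p_1\in(p_c,1)$ such that $\|T_{p_1}\|_2<\infty$;*

(b) *as $p\uparrow p_c$, the expected size of the cluster of each vertex lies between two positive multiples of $(p_c-p)^{-1}$.*

This is our only use of the preprint [18]. Statement (b) follows from (a) through the triangle condition [1, 12]. Statement (a) was proved earlier by Hutchcroft [10] for nonamenable hyperbolic graphs and for nonunimodular graphs. We fix $p_1$ from now on.

We also use the analyticity of $\chi$ on $[0,p_c)$, which goes back to Kesten and is proved for quasi-transitive graphs in [5]. For the Harris and BK inequalities, see [6]. We apply the latter only to increasing events witnessed by finitely many open edges.

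The following estimate is due to Hutchcroft [11]. We include the short proof.

LEMMA 2.2. *Let $L_n(x,y)$ be the $P_{p_1}$-probability that $x$ and $y$ are joined by an open simple path of length at least $n$. Then $\|L_n\|_2\le Ce^{-cn}$.*

PROOF. A simple path of length at least $n+k$ can be cut at any of $k+1$ distinct vertices so that the first part has length at least $n$. The BK inequality therefore gives $(k+1)L_{n+k}\le L_nT_{p_1}$ entrywise. Choose $k$ with $k+1\ge2\|T_{p_1}\|_2$ and iterate, using that $L_0=T_{p_1}$ and that $L_n$ decreases in $n$. □

2.2. *Doubly connected vertices.* Let $W\subset V$ be finite and nonempty. A *fork* from $x$ to $W$ is a pair of edge-disjoint simple paths from $x$, each ending at its first vertex in $W$. Both paths are trivial if $x\in W$. The length of a fork is its total number of edges. Let $D(W)$ be the set of vertices having an open fork to $W$.

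Although $p_1$ is supercritical, this set is small. The proof is a moment argument in the spirit of the tree-graph bounds of [1].

LEMMA 2.3. *If $|W|\le2$, then $E_{p_1}e^{c|D(W)|}\le C$.*

PROOF. One of the two paths in a fork of length at least $\ell$ has length at least $\ell/2$. Let $W'$ be any finite set. By the BK and Cauchy–Schwarz inequalities and Lemma 2.2, the expected number of vertices with an open fork to $W'$ of length at least $\ell$ is at most
$$2\sum_x(L_{\lceil \ell/2\rceil}\mathbf 1_{W'})(x)\,(T_{p_1}\mathbf 1_{W'})(x)\le Ce^{-c\ell}|W'|.\tag{1}$$

Fix an enumeration of all forks. Given vertices $x_1,\dots,x_k$, put $W_0=W$. Inductively, let $\phi_j$ be the first open fork from $x_j$ to $W_{j-1}$, if there is one, and obtain $W_j$ by adding its vertices to $W_{j-1}$. If every $x_j$ lies in $D(W)$, then all these forks exist. If $\phi_j$ has length $\ell_j$, then $|W_j|\le2+\ell_1+\dots+\ell_j$.

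Prescribing $\phi_1,\dots,\phi_{j-1}$ amounts to requiring that their edges be open and that a decreasing event hold for the other edges. The edges required to be open have both endpoints in $W_{j-1}$, so no fork to $W_{j-1}$ uses them. By the Harris inequality, the bound (1) with $W'=W_{j-1}$ remains valid conditionally on $\phi_1,\dots,\phi_{j-1}$. Summing over $x_k,\dots,x_1$ in this order, we get
$$E_{p_1}|D(W)|^k\le C^k\sum_{\ell_1,\dots,\ell_k\ge0}(2+\ell)^ke^{-c\ell},\qquad \ell=\ell_1+\dots+\ell_k.$$
Since $(2+\ell)^k\le k!\,(2/c)^ke^{c(2+\ell)/2}$, the right side is at most $k!\,C^k$ with a new constant $C$. Summing the exponential series proves the lemma. □

**3. Pieces and beads.** Fix a small $\varepsilon>0$ and put
$$p_0=p_c-\varepsilon,\qquad p=p_0+(1-p_0)z,\qquad \rho=\frac{2\varepsilon}{1-p_0}.$$
The disc $|z|<\rho$ corresponds to $|p-p_0|<2\varepsilon$, which contains $\Omega=\{|p-p_c|<\varepsilon\}$. The constants $C,c$ do not depend on $\varepsilon$. We write $C_\varepsilon$ for constants that may.

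Let $\omega$ be the set of open edges at parameter $p_0$, with probability and expectation denoted by $P$ and $\mathrm E$. For $z\in[0,1]$, adding each edge to $\omega$ independently with probability $z$ produces percolation with parameter $p$. We will expand in the added edges.

3.1. *The definition.* Let $A\subset V$ be finite, and let $\mathcal G-A$ be the graph with the vertices of $A$ deleted. The *pieces* of $\mathcal G-A$ are the clusters of $\omega$ in this graph. They are almost surely finite. Denote the piece containing $v$ by $[v]$.

For a finite set $F$ of edges of $\mathcal G-A$, let $F/\omega$ be the multigraph whose vertices are the pieces and whose edges are the elements of $F$. For $v,x\notin A$, define
$$\delta(F;v,x)=\sum_{F'\subset F}(-1)^{|F\setminus F'|}\,\mathbf 1\{[v]\text{ and }[x]\text{ are connected in }F'/\omega\}.$$

DEFINITION 3.1. The set $F$ is a *chain* from $v$ to $x$ if $[v]$ and $[x]$ are connected in $F/\omega$ and every edge of $F$ lies on a simple path between them. A chain is a *bead* if none of its edges separates $[v]$ from $[x]$ in $F/\omega$. The *support* of a bead is the union of $[v]$ and the pieces containing endpoints of its edges.

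In particular, the empty set is a bead from $v$ to each vertex of $[v]$. We always have $|\delta(F;v,x)|\le2^{|F|}$. Moreover, $\delta(F;v,x)=0$ unless $F$ is a chain: if an edge lies on no simple path from $[v]$ to $[x]$, then the terms with and without it cancel.

LEMMA 3.2. *The chains $F$ from $v$ to $x$ in $\mathcal G-A$ that are not beads correspond bijectively, through $F=F_1\cup\{uv'\}\cup F_2$, to the following data:*

- *a bead $F_1$ from $v$ to some vertex $u$ in $\mathcal G-A$, with support $S$;*
- *an edge $uv'$ with $v'\notin A\cup S$;*
- *a chain $F_2$ from $v'$ to $x$ in $\mathcal G-(A\cup S)$.*

*Moreover, $\delta(F;v,x)=\delta(F_1;v,u)\,\delta(F_2;v',x)$.*

PROOF. All simple paths from $[v]$ to $[x]$ cross the separating edges in the same order and direction. Let $uv'$ be the first such edge, and let $F_1,F_2$ be the parts of $F$ on its two sides. Splitting the paths at $uv'$ shows that $F_1$ is a bead and $F_2$ is a chain, and that they share no piece. Since $S$ is a union of pieces, deleting it leaves the other pieces unchanged.

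Conversely, given the listed data, simple paths in $F_1/\omega$ and $F_2/\omega$ concatenate through $uv'$ to simple paths. Hence $F$ is a chain with first separating edge $uv'$.

Finally, $F'\subset F$ connects $[v]$ to $[x]$ exactly when it contains $uv'$, the set $F'\cap F_1$ connects $[v]$ to $[u]$, and $F'\cap F_2$ connects $[v']$ to $[x]$. Thus the sum defining $\delta$ factors. □

For $v\notin A$ and finite $S\subset V\setminus A$, define the polynomial
$$\beta^A(v;S,u)=\sum_Fz^{|F|}\,\mathrm E\big[\delta(F;v,u);\ F\text{ is a bead from $v$ to $u$ in $\mathcal G-A$ with support }S\big].$$
A *step* is a pair $(S,v')$ with $v'\in V\cup\{\dagger\}$, where $\dagger$ marks the end of a chain. Its weight is
$$w^A(v;S,\dagger)=\sum_u\beta^A(v;S,u),\qquad w^A(v;S,v')=z\sum_{u\sim v'}\beta^A(v;S,u)\quad(v'\in V\setminus(A\cup S)).$$
In all other cases, including $v\in A$, the weight is zero.

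Let $S^+$ consist of $S$ and its neighbors. A nonzero weight requires $S$ to be connected, $v\in S$ and $v'\in S^+\cup\{\dagger\}$. The expectation defining $\beta^A$ involves only edges that meet $S$. Therefore
$$w^{A\cup A'}(v;S,v')=w^{A'}(v;S,v')\qquad\text{if }A\cap S^+=\varnothing.\tag{2}$$

3.2. *Estimates of the weights.* Define $\bar w^A$ in the same way as $w^A$, with $z$ replaced by $\rho$ and $\delta$ by $2^{|F|}$. For $|z|\le\rho$, the absolute values of the monomials of $w^A$ sum to at most $\bar w^A$. If $v'\neq\dagger$, they sum to at most $(|z|/\rho)\bar w^A$.

The next lemma says that the steps have bounded total mass but small $\ell^2$ norm.

LEMMA 3.3. *If $\varepsilon$ is small enough, there are kernels $Q$ and $R$ with*
$$\|Q\|_2\le C\varepsilon,\qquad\|Q\|_\infty\le C,\qquad\|R\|_2+\|R\|_\infty\le C_\varepsilon,$$
*such that, for every finite $A$ and all $v,y\in V$,*
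$$\sum_S\bar w^A(v;S,y)\le Q(v,y),\qquad\sum_{(S,v'):\,y\in S^+}\bar w^A(v;S,v')\le R(v,y).\tag{3}$$
*In particular, $\sum_{(S,v')}|S|\,\bar w^A(v;S,v')\le\|R\|_\infty$.*

PROOF. Let $\mathcal E(F;a,b,b')$ be the event that $\omega\cup F$ has a finite 2-edge-connected subgraph containing $a,b,b'$ and all edges of $F$. This event is increasing in $\omega$. Define the symmetric kernel
$$B(a,b)=\sum_{b'}\sum_{|F|\ge2}(2\rho)^{|F|}P(\mathcal E(F;a,b,b')).$$

We first bound $B$. Let $\xi$ be an independent percolation with parameter $\sigma=p_1-p_c$, so that $\omega\cup\xi$ has parameter at most $p_1$. The event $F\subset\xi$ has probability $\sigma^{|F|}$. If it occurs together with $\mathcal E(F;a,b,b')$, then by Menger's theorem $b$, $b'$ and the endpoints of $F$ lie in the set $D(\{a\})$ of $\omega\cup\xi$. Writing $n=|D(\{a\})|$ and $s=2\rho/\sigma$, we obtain from Lemma 2.3, for small $\varepsilon$,
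$$\sum_bB(a,b)\le E_{p_1}\Big[n^2\sum_{k\ge2}\binom{dn}{k}s^k\Big]\le(ds)^2E_{p_1}\big[n^4e^{dsn}\big]\le C\varepsilon^2.$$

Put $T=T_{p_0}$. By Theorem 2.1, $\|T\|_2\le C$ and $\|T\|_\infty\le C/\varepsilon$. Both norms of $BT$ are therefore at most $C\varepsilon$. For small $\varepsilon$, it follows that
$$U=\sum_{r\ge0}T(BT)^r\qquad\text{satisfies}\qquad\|U\|_2\le C,\quad\|U\|_\infty\le C/\varepsilon.$$

Now let $F$ be a bead from $v$ to $u$ in $\mathcal G-A$. Lift each simple path from $[v]$ to $[u]$ in $F/\omega$ to a simple path from $v$ to $u$ in $\omega\cup F$, using open paths inside the pieces. Let $H$ be the union of these finitely many lifts. It contains $F$.

Every bridge of $H$ separates $v$ from $u$, so the 2-edge-connected components of $H$ are arranged in a line. Since $F$ is a bead, each of its edges is avoided by some lift and hence is not a bridge. A cycle of $H$ through an edge of $F$ contains a second edge of $F$, because the endpoints of the first lie in different pieces. Thus, if $H_1,\dots,H_r$ are the components containing edges of $F$, listed in order, then the sets $F_i=F\cap E(H_i)$ partition $F$ and satisfy $|F_i|\ge2$.

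Fix one of the lifts, and let $a_i,b_i$ be its first and last vertices in $H_i$. Put $b_0=v$ and $a_{r+1}=u$. The segments of this lift from $b_i$ to $a_{i+1}$ are $\omega$-open. Hence the events
$$\{b_i\leftrightarrow a_{i+1}\}\quad(0\le i\le r),\qquad\mathcal E(F_i;a_i,b_i,b_i)\quad(1\le i\le r)$$
occur disjointly in $\omega$. Applying the BK inequality and summing over $r$, $a_i$, $b_i$ and $F_i$ gives
$$\sum_F(2\rho)^{|F|}P(F\text{ is a bead from $v$ to $u$ in }\mathcal G-A)\le U(v,u).$$
We may therefore take $Q=\rho UJ$, where $J$ is the adjacency matrix of $\mathcal G$.

Suppose, in addition, that $y$ belongs to the support of $F$. Let $H'$ be the union of the $H_i$ and the segments above. It contains $v$ and all endpoints of $F$, so there is an $\omega$-open path from $y$ to $H'$. Stop this path at its first vertex $x$ in $H'$. It is then edge-disjoint from $H'$ and contributes a further factor $T(x,y)$ in the BK inequality. There are two cases.

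- If $x$ lies on a segment, we split that segment at $x$. The total contribution is at most $\sum_xU(v,x)U(x,u)T(x,y)$.
- If $x\in H_i$, we replace $\mathcal E(F_i;a_i,b_i,b_i)$ by $\mathcal E(F_i;a_i,x,b_i)$. The parts before and after $H_i$ contribute at most $U(v,a_i)$ and $U(b_i,u)$. Summing over $u$ gives a factor at most $\|U\|_\infty$, and summing then over $b_i$ and $F_i$ gives $B(a_i,x)$.

After summation over $u$, the two cases together contribute at most $\|U\|_\infty\big((U+UB)T\big)(v,y)$. Since $u$ has at most $d$ neighbors, the second inequality in (3) holds with
$$R=(1+d\rho)\,\|U\|_\infty\,(U+UB)\,T\,(1+J).$$
The last assertion of the lemma follows by summing that inequality over $y$. □

3.3. *The expansion.* For $v\notin A$, let $f(v,A)$ be the expected size of the cluster of $v$ in $\mathcal G-A$ at parameter $p$. Thus $f(o,\varnothing)=\chi(p)$. We also put $f(\dagger,A)=1$.

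A *walk* from $v_0=v$ is a finite sequence of steps $(S_j,v_j)$ in which only the last $v_j$ may equal $\dagger$. Write $A_j=S_1\cup\dots\cup S_j$, with $A_0=\varnothing$, and
$$w_j^A=w^{A\cup A_{j-1}}(v_{j-1};S_j,v_j).$$
Define $\bar w^A_j$ in the same way.

LEMMA 3.4. *For all sufficiently small $z>0$ and all $v\notin A$,*
$$f(v,A)=\sum_{n\ge1}\ \sum_{\text{walks of $n$ steps ending in }\dagger}w_1^A\cdots w_n^A.\tag{4}$$
*The series converges absolutely, and it still does if some factors $w_j^A$ are replaced by $w_j^\varnothing$.*

PROOF. Sum the majorants from the last step backward. By Lemma 3.3, whichever deleted sets are used, the walks of $n$ steps contribute at most $\|R\|_\infty(z\|Q\|_\infty/\rho)^{n-1}$. This decays geometrically for small $z$.

Now consider
$$\sum_x\sum_Fz^{|F|}\,\mathrm E\,\delta(F;v,x).\tag{5}$$
Split each chain into beads by Lemma 3.2. Whether $F_1$ is a bead from $v$ to $u$ with support $S$, and the value of $\delta(F_1;v,u)$ in that case, depend only on edges meeting $S$. These are independent of the edges of $\mathcal G-(A\cup S)$, so the expectations factor. Doing this first with $2^{|F_i|}$ in place of $\delta$ for each bead shows that (5) converges absolutely. Doing it with $\delta$ shows that (5) equals the right side of (4).

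If edges are added to $\omega$ only inside a finite set $E'$, then by Möbius inversion the probability that $v$ is connected to $x$ in $\mathcal G-A$ is $\sum_{F\subset E'}z^{|F|}\mathrm E\,\delta(F;v,x)$. Letting $E'$ exhaust the edges of $\mathcal G-A$ and summing over $x$ identifies (5) with $f(v,A)$. □

**4. The first moment matrix.** The series (4) need not converge near $p_c$. We will rearrange it into a linear equation whose coefficients converge on the whole disc $|z|<\rho$. The rearrangement is related to the lace expansion [8]. That expansion requires a weak interaction between consecutive steps, and here compactness takes the place of this requirement.

4.1. *The space of types.* A *type* is an $Aut(\mathcal G)$-orbit of pairs $(v,A)$ such that $A$ is finite, $v\notin A$ and $A\cup\{v\}$ is connected. The set $A$ records the past, much as the color of a piece does in [19]. For each $N$, there are finitely many types with $|A|\le N$. Let $\mathbf X$ be the Banach space of complex functions $g$ on the types with finite norm
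$$\|g\|=\sup_{(v,A)}\frac{|g(v,A)|}{(1+|A|)^{1/2}}.$$
For $p<p_c$, the function $f$ is bounded, so it belongs to $\mathbf X$.

Take $z>0$ small. We compare (4) for $A$ and for $\varnothing$ using the identity
$$\prod_jw_j^A-\prod_jw_j^\varnothing=\sum_k\Big(\prod_{j<k}w_j^A\Big)(w_k^A-w_k^\varnothing)\prod_{j>k}w_j^\varnothing.$$
The geometric bound in the proof of Lemma 3.4 allows us to sum over the steps after the $k$th first. By (4), they sum to $f(v_k,A_k)$. Expanding $f(v,\varnothing)$ according to its first step as well, we obtain
$$\begin{aligned}f(v,A)={}&\sum_{(S,v')}w^\varnothing(v;S,v')\,f(v',S)\\&+\sum_{k\ge1}\ \sum_{\text{walks of $k$ steps}}\Big(\prod_{j<k}w_j^A\Big)(w_k^A-w_k^\varnothing)\,f(v_k,A_k).\end{aligned}\tag{6}$$
Note that $A$ no longer appears in the arguments of $f$ on the right. In every nonzero term, the argument is a type or has first coordinate $\dagger$. Collecting the latter terms in $b(z)$, we write (6) as
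$$f=b(z)+\mathcal M(z)f,\tag{7}$$
where $\mathcal M(z)$ is linear.

LEMMA 4.1. *If $\varepsilon$ is small enough, then $b(z)\in\mathbf X$ and $\mathcal M(z)$ is a bounded operator on $\mathbf X$ for $|z|<\rho$. Both depend holomorphically on $z$, we have $\mathcal M(0)=0$, and*
$$|(\mathcal M(z)g)(v,A)|\le C_\varepsilon(1+|A|)^{1/4}\|g\|.\tag{8}$$

PROOF. By Lemma 3.3, the first sum in (6) is controlled by
$$\sum_{(S,v')}\bar w^\varnothing(v;S,v')(1+|S|)^{1/2}\le2\|R\|_\infty.$$

For the second sum, let $\mu_k$ be the measure that gives a walk of $k$ steps from $v$ the mass
$$\Big(\prod_{j<k}\bar w_j^A\Big)(\bar w_k^A+\bar w_k^\varnothing).$$
By (2), only walks in $I_k=\{A\cap S_k^+\ne\varnothing\}$ contribute to (6). Summing from the last step backward and using (3), we find
$$\mu_k(I_k)\le2\,(Q^{k-1}R\,\mathbf 1_A)(v)\le2\|Q\|_2^{k-1}\|R\|_2|A|^{1/2}\le C_\varepsilon(C\varepsilon)^k|A|^{1/2}.$$

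On the other hand, $1+|A_k|\le2\sum_{j\le k}|S_j|$. When we integrate $|S_j|$, steps $j$ and $k$ together contribute a factor at most $C_\varepsilon$, and every other step contributes at most $\|Q\|_\infty\le C$. Hence
$$\int(1+|A_k|)\,d\mu_k\le C_\varepsilon\,k\,C^k.$$
The Cauchy–Schwarz inequality now gives
$$\int_{I_k}(1+|A_k|)^{1/2}\,d\mu_k\le C_\varepsilon\,k^{1/2}(C^2\varepsilon)^{k/2}|A|^{1/4}.$$

Since $C$ is independent of $\varepsilon$, we can assume $C^2\varepsilon<1$ and sum over $k$. This proves (8), and also $|b(z)(v,A)|\le C_\varepsilon(1+|A|)^{1/4}$. The majorants $\bar w$ dominate the weights monomial by monomial. Therefore the coefficients of $z^n$ in $b$ and $\mathcal M$ have norms at most $C_\varepsilon\rho^{-n}$, and both are holomorphic. Finally, every step that does not end in $\dagger$ carries a factor $z$, so $\mathcal M(0)=0$. □

4.2. *Reduction to finitely many types.* We now fix $\varepsilon$ as in Lemma 4.1.

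THEOREM 1.1(i). *There are a finite matrix $M(p)$ and a function $a(p)$, holomorphic in $\Omega$, such that $\det(1-M)\not\equiv0$ and $\chi\det(1-M)=a$ for real $p<p_c$ in $\Omega$. Moreover, $\det(1-M(p_c))=0$.*

PROOF. Let $\Pi$ be multiplication by the indicator of $\{|A|\le N\}$. It is a projection of finite rank on $\mathbf X$. By (8),
$$\|(1-\Pi)\mathcal M(z)\|\le C_\varepsilon(1+N)^{-1/4}\qquad(|z|<\rho).$$
Choose $N$ so that this is at most $1/2$. Then $K=(1-(1-\Pi)\mathcal M)^{-1}$ is holomorphic in $|z|<\rho$. Define
$$M=\Pi\,\mathcal M K\big|_{\Pi\mathbf X}.$$
This is a holomorphic matrix indexed by the types with $|A|\le N$. It vanishes at $z=0$, so $\det(1-M)\not\equiv0$.

For small $z>0$, equation (7) gives $f=K(\Pi f+(1-\Pi)b)$ and then
$$(1-M)\,\Pi f=\Pi b+\Pi\,\mathcal MK(1-\Pi)b.$$
By Cramer's rule, $\det(1-M)f$ agrees for small $z>0$ with an $\mathbf X$-valued function that is holomorphic in $|z|<\rho$. Let $a$ be the value of this function at $(o,\varnothing)$, and regard $a$ and $M$ as functions of $p$.

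We have $\chi\det(1-M)=a$ just to the right of $p_0$. Both sides are analytic on $(p_0,p_c)$, so the identity holds on that whole interval. Since $\chi(p)\to\infty$ as $p\uparrow p_c$, the determinant vanishes at $p_c$. □

THEOREM 1.1(ii). *The function $m$ is holomorphic near $[0,p_c]$, and $p_c$ is the smallest positive root of $m(p)=1$. This root is simple.*

PROOF. By part (i), $\chi$ has a meromorphic extension to $\Omega$. By Theorem 2.1(b), its pole at $p_c$ is simple. Hence $1/\chi$ is holomorphic near $p_c$ and has a simple zero there. On $[0,p_c)$, the function $\chi$ is analytic and $1\le\chi<\infty$, so $1/\chi$ is analytic and positive. □

4.3. *The algorithm.* The Taylor series of $m$ at $0$ need not converge at $p_c$. We overcome this by a polynomial change of variable, as in Barvinok's interpolation method [2].

THEOREM 1.1(iii). *For a suitable $\varphi\in\mathbb Q[t]$, the Taylor polynomials $m_n$ of $m\circ\varphi$ lie in $\mathbb Q[t]$ and are computable in time $e^{O(n)}$ from the ball of radius $n+1$. For large $n$, the equation $m_n(t)=1$ has roots in $[0,1]$, and all of them satisfy $|\varphi(t)-p_c|\le Ce^{-cn}$.*

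PROOF. By part (ii), we can choose $q>p_c$ such that $m$ is holomorphic in an open rectangle $\mathcal U\supset[0,q]$ and $m>1$ on $(p_c,q]$. For $\kappa>0$, consider
$$\psi(t)=-\kappa\log\big(1-(1-e^{-q/\kappa})t\big).$$
Its Taylor series has nonnegative coefficients and radius of convergence greater than one, with $\psi(0)=0$ and $\psi(1)=q$. For $|t|\le1$,
$$-\kappa\log2\le\operatorname{Re}\psi(t)\le q,\qquad|\operatorname{Im}\psi(t)|\le\kappa\pi/2.$$
For small $\kappa$, therefore, $\psi$ maps the closed unit disc into $\mathcal U$. Truncating the series and rounding its coefficients down gives a rational polynomial $\varphi$ with nonnegative coefficients that also maps the closed unit disc into $\mathcal U$. We can arrange that $\varphi(0)=0$, $\varphi'(0)>0$ and $p_c<\varphi(1)\le q$.

The function $m\circ\varphi$ is holomorphic in a disc of radius greater than one. Hence $|m_n-m\circ\varphi|\le Ce^{-cn}$ on $[0,1]$. For large $n$, we have $m_n(0)=0$ and $m_n(1)>1$, so a root exists. The only zero of $m\circ\varphi-1$ in $[0,1]$ is the simple zero $t_c$ with $\varphi(t_c)=p_c$. Thus $|m(\varphi(t))-1|\ge c|t-t_c|$ on $[0,1]$, and the error bound follows.

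It remains to compute $m_n$. Near $p=0$,
$$\chi(p)=\sum_H|V(H)|\,p^{|E(H)|}(1-p)^{|\partial H|},$$
where $H$ runs over the finite connected subgraphs containing $o$, and $\partial H$ is the set of edges outside $E(H)$ that meet $V(H)$. A subgraph with $k$ edges is traced by a path of length $2k$ from $o$ that uses each edge twice. Thus there are at most $d^{2k}$ such subgraphs, and they can be listed in time $e^{O(k)}$.

Only subgraphs with at most $n$ edges affect the coefficients of $\chi$ up to order $n$. These coefficients are integers, and the constant term is $1$. We obtain $m_n$ from them by inverting and composing truncated power series. □

PROOF OF COROLLARY 1.2. The ball of radius $n+1$ can be constructed in time $e^{O(n)}$. Compute $m_n$, locate a root of $m_n=1$ within $2^{-n}$ by bisection, and apply $\varphi$. The error is at most $Ce^{-cn}$, so $n=O(\log(1/\eta))$ suffices. □

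**5. Connection probabilities and amenability.**

THEOREM (1.3). *If $p_c<1$, then $\mathcal G$ is nonamenable if and only if the functions $T_p(x,y)$ have uniformly bounded holomorphic extensions to a disc centered at $p_c$.*

PROOF. Let $\mathcal G$ be nonamenable, and take $A=\varnothing$ in Section 3. If $F$ is a chain from $x$ to $y$, then each of its edges lies on a simple path from $x$ to $y$ in $\omega\cup F$. All endpoints of $F$ therefore belong to the set $D(\{x,y\})$ of $\omega\cup F$. Using $\xi$ and $\sigma$ as in the proof of Lemma 3.3, we get, for small $\varepsilon$,
$$\sum_F\rho^{|F|}\,\mathrm E|\delta(F;x,y)|\le E_{p_1}\big[(1+2\rho/\sigma)^{d|D(\{x,y\})|}\big]\le C.$$
Thus $\sum_Fz^{|F|}\mathrm E\,\delta(F;x,y)$ is holomorphic and bounded by $C$ in $|z|<\rho$. By the Möbius inversion in Lemma 3.4, it equals $T_p(x,y)$ for $0\le z<\rho$. This gives the required extensions to $\Omega$.

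Now suppose that $\mathcal G$ is amenable and that such extensions exist. Choose distinct vertices $y_n$. By Montel's theorem, a subsequence of the functions $T_p(o,y_n)$ converges to a holomorphic function on the disc. The limit vanishes for real $p<p_c$, where $\chi$ is finite, so it vanishes identically.

For $p>p_c$, however, the infinite cluster is unique by the Burton–Keane theorem (see [15]). The Harris inequality then gives $T_p(o,y_n)\ge\min_vP_p(v\leftrightarrow\infty)^2>0$, a contradiction. □

**6. Finitely presented groups.** A real number is *computable* if some algorithm approximates it by rationals to any prescribed accuracy. Every real algebraic number is computable. In this section, Cayley graphs are simple and may be finite, in which case we put $p_c=1$.

6.1. *Lower bounds from a presentation.*

LEMMA 6.1. *There is an algorithm that, given a finite group presentation and a rational $p\in(0,1)$, halts if and only if $p<p_c$ for the corresponding Cayley graph $\mathcal G$.*

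PROOF. For a rooted graph, let $b_n$ be the expected number of vertices joined to the root by an open path of length at most $n$. We claim that, on $\mathcal G$,
$$p<p_c\quad\Longleftrightarrow\quad b_n\le n\text{ for some }n\ge1.\tag{9}$$
If $p<p_c$, then $b_n\le\chi(p)<\infty$ for all $n$, which gives one direction.

Conversely, suppose that $b_n\le n$. Since $b_0=1$, some increment $s_j=b_j-b_{j-1}$ is less than $1$. As $s_j$ is a polynomial in $p$, the same holds at some $p'\in(p,1)$. Work at $p'$ and explore the cluster breadth first to depth $j$. Every vertex at depth between $j$ and $N$ is reached from a vertex at depth $j$ by at most $N$ unexplored open edges. Hence $b_N\le b_{j-1}+s_jb_N$ for all $N$. It follows that $\chi(p')<\infty$, so $p<p'\le p_c$. This proves (9).

The equalities between words that hold in the group can be enumerated. Take the words of length at most $n$ in the generators and their inverses. Identify them according to the equivalence relation generated by the equalities between such words found in the first $k$ steps of the enumeration. Join the classes of $w$ and $wx$ whenever they differ, $|w|<n$ and $x$ is a letter. Call this finite simple graph $\mathcal H_{n,k}$, and root it at the empty word. For fixed $n$ and large $k$, we have $b_n(\mathcal H_{n,k})=b_n(\mathcal G)$.

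For every $k$, we have $b_n(\mathcal G)\le b_n(\mathcal H_{n,k})$, by the lifting argument of [3]. Indeed, explore $\mathcal G$ breadth first to depth $n$, testing only edges that lead to unreached vertices. Each reached vertex $g$ carries a word $w$ whose length is its depth. To test the edge from $g$ to $gx$, use the state of the edge between the classes of $w$ and $wx$. If it is open, assign $wx$ to $gx$. Distinct tested edges have distinct lifts, so this simulates percolation on $\mathcal G$. The reached vertices lift to distinct vertices within open distance $n$ of the root, which proves the inequality.

The algorithm computes the rational numbers $b_n(\mathcal H_{n,k})$ for all $n,k\ge1$ and halts when one of them is at most $n$. It is correct by (9). □

6.2. *The word problem.* We use the following theorem of Martineau and Severo [16]. If a nontrivial group $N$ acts freely on the vertices of $\mathcal G$ by automorphisms, both $\mathcal G$ and $\mathcal G/N$ are quasi-transitive, and $p_c(\mathcal G)<1$, then $p_c(\mathcal G)<p_c(\mathcal G/N)$. For a finite quotient, this inequality holds by our convention.

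THEOREM (1.4). *A Cayley graph $\mathcal G$ of a finitely presented nonamenable group $G$ has computable $p_c$ if and only if $G$ has solvable word problem. Some finitely presented group $H*\mathbb Z$ has transcendental $p_c$ for every finite generating set.*

PROOF. If the word problem is solvable, then the balls of $\mathcal G$ can be constructed, and $p_c$ is computable by Theorem 1.1(iii).

Conversely, suppose that $p_c(\mathcal G)$ is computable, and fix a finite presentation of $G$ on the given generators. For a word $w$, let $\mathcal G_w$ be the Cayley graph of the presentation with $w$ added as a relator. By the theorem of Martineau and Severo, $w\ne1$ in $G$ if and only if some rational $p$ satisfies
$$p_c(\mathcal G)<p<p_c(\mathcal G_w).$$
Each of these inequalities can be confirmed in finite time when it is true, the first by assumption and the second by Lemma 6.1. Hence the nontrivial words are recursively enumerable. So are the trivial words, and the word problem is solvable.

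Finally, by the Novikov–Boone theorem, there is a finitely presented group $H$ with unsolvable word problem. The group $H*\mathbb Z$ is finitely presented and nonamenable, and its word problem is unsolvable. For each of its Cayley graphs, $p_c$ is therefore not computable, and hence transcendental. □
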